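\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\Exp{\textup{Exp}}
\def\wt{\widetilde}
\def\eps{\varepsilon}
\def\bt{\mathbf t}
\def\bd{\mathbf d}
\def\by{\mathbf y}
\def\err{\mathcal E}

\title{The current deficit in the slow bond problem\\ is exponentially small}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the slow bond problem of Janowsky and Lebowitz, the rate of one bond of the totally asymmetric simple exclusion process is lowered from $1$ to $1-\eps$. Costin, Lebowitz, Speer and Troiani predicted that the maximal current then drops by an amount of order $e^{-a/\eps}$. The drop is known to be positive and smaller than every power of $\eps$. We prove that it is at most $\exp(-\eps^{-1}|\log\eps|^{-C})$. This is the upper half of the prediction, up to a logarithmic factor in the exponent. We also show that the corner growth model of size $n$ keeps its Tracy--Widom fluctuations under a diagonal defect of strength nearly $1/\log n$. The proof rests on the independence of Busemann increments whose geodesics cross, which we apply to a whole family of directions on each side of the defect, one for every length scale.
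\end{abstract}

\section{Introduction}

A basic test of a universality class is whether its large-scale behavior survives a small localized defect. For a simple random walk rewarded by $\eps$ at each visit to the origin, the answer is classical. The walk makes about $n^{1/2}$ visits in $n$ steps, the reward is felt when $n$ is of order $\eps^{-2}$, and the free energy changes by order $\eps^2$.

In the Kardar--Parisi--Zhang (KPZ) class the same count is inconclusive. A geodesic of length $n$ visits the line between its endpoints about $n^{1/3}$ times, and its weight also fluctuates on the scale $n^{1/3}$. A line defect is therefore marginal, and renormalization arguments suggest that it is felt only at exponentially large scales \cite{HN}.

The best known form of this question is the \textit{slow bond problem} \cite{JL1,JL2}. One bond of the totally asymmetric simple exclusion process (TASEP) is given rate $1-\eps$, and one asks how far the maximal current $J(\eps)$ falls below $1/4$. For two decades it was disputed whether it falls at all for small $\eps$. From an analysis of series expansions, Costin, Lebowitz, Speer and Troiani \cite{CLST} predicted the essential singularity
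\begin{equation}\label{pred}
\tfrac14-J(\eps)\approx \textup{const}\cdot e^{-a/\eps},\qquad a\approx 2.
\end{equation}

The defect destroys the exact formulas of TASEP, and rigorous progress has come from the geometry of last-passage percolation. Basu, Sidoravicius and Sly \cite{BSS} proved that $J(\eps)<1/4$ for every $\eps>0$. Sarkar, Sly and Zhang \cite{SSZ} proved that $1/4-J(\eps)$ vanishes faster than any power of $\eps$. To approach \eqref{pred}, one has to follow the effect of the defect through about $1/\eps$ dyadic scales. An estimate that loses a constant factor at every scale is of no use for this.

The coupling method provides estimates without such losses. Shen \cite{Shen} showed that Busemann increments in different directions are independent when their geodesics are forced to cross. He used this to split the event that a profile peaks at a given point into independent left and right halves. We carry out this splitting at all scales at once, and obtain the upper bound in \eqref{pred} up to a power of $|\log\eps|$ in the exponent.

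\section{Main results}

\subsection{The corner growth model}

Let $\{\omega_v\}_{v\in\Z^2}$ be i.i.d.\ $\Exp(1)$ weights, where $\Exp(a)$ has rate $a$. For $p\le q$, let $G(p,q)$ be the largest weight of an up-right path from $p$ to $q$, both endpoints included. A maximizing path is a \textit{geodesic}. The shape function is $g(x,y)=(\sqrt x+\sqrt y)^2$.

We write $\mathbf i=(i,i)$ for diagonal points. The point $p=(x,y)$ lies on \textit{row} $y$ and has \textit{offset} $o(p)=x-y$. Intervals are intervals of integers.

\subsection{The slow bond}

Let $0<\eps\le1/2$. For $T\subset\Z$, we \textit{reinforce} $T$ by dividing $\omega_{\bt}$ by $1-\eps$ for each $t\in T$. The resulting last-passage values are $G^T$, and $G^\eps=G^{\Z}$. By the usual correspondence with TASEP \cite{Sep,BSS},
\[
J(\eps)=1/\mu(\eps),\qquad\text{where}\quad \mu(\eps)=\lim_{n\to\infty}n^{-1}\E\, G^\eps(\mathbf 1,\mathbf n),
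\]
and $\mu(0)=4$. We measure the effect of the defect on an interval $I$ by the \textit{gain}
\[
\Delta(I)=\max_{i\le j\text{ in }I}\big[G^\eps(\mathbf i,\mathbf j)-G(\mathbf i,\mathbf j)\big],\qquad \Delta(\emptyset)=0,\qquad \Delta_n=\Delta([1,n]).
\]

\subsection{Busemann function}

All Busemann functions below belong to the model without the defect. For $a\in(0,1)$ let $\xi[a]=(a^2,(1-a)^2)$, and define the almost sure limits
\[
B^a(p,q)=\lim_u\,[G(u,q)-G(u,p)],\qquad \wt B^a(p,q)=\lim_w\,[G(p,w)-G(q,w)].
\]
Here $u$ and $w$ go to infinity in the directions $-\xi[a]$ and $\xi[a]$. A rotation by $180^\circ$ exchanges $B^a$ and $\wt B^a$. We use the following standard facts, for which see \cite[Section 2]{FS}.

Both functions are additive, that is, $B^a(p,q)+B^a(q,r)=B^a(p,r)$. Along a down-right path, the nearest-neighbor increments of either function are independent. They are $\Exp(a)$ on horizontal edges and $\Exp(1-a)$ on vertical edges. For $p\le q$,
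\begin{equation}\label{rec}
B^a(p,q)\ge G(p,q)-\omega_p,\qquad \wt B^a(p,q)\ge G(p,q)-\omega_q .
\end{equation}
The first inequality is an equality if $p$ is on the semi-infinite geodesic from $q$ in direction $-\xi[a]$. The second is an equality if $q$ is on the semi-infinite geodesic from $p$ in direction $\xi[a]$. We call these paths the \textit{backward} and \textit{forward $a$-geodesics}.

\subsection{Main results}

\begin{theorem}\label{main}
There are constants $C,\eps_0>0$ such that for $0<\eps\le\eps_0$,
\[
\frac14-J(\eps)\le \exp\Big(-\frac1{\eps\,|\log\eps|^{C}}\Big).
\]
\end{theorem}

We deduce this from a finite-size statement. It says that the first-order estimate $\eps n^{1/3}$ for the gain remains valid, up to logarithms of $\eps$, until $n$ is exponentially large.

\begin{theorem}\label{finite}
There are constants $C,\eps_0>0$ such that for $0<\eps\le\eps_0$,
\[
\E\,\Delta_n\le \eps\,|\log\eps|^{C}\,n^{1/3}\qquad\text{whenever}\quad 1\le n\le\exp\Big(\frac1{\eps\,|\log\eps|^{C}}\Big).
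\]
\end{theorem}

\begin{corollary}\label{tw}
There is a constant $C$ such that if $0<\eps_n\le(\log n)^{-1}(\log\log n)^{-C}$, then $2^{-4/3}n^{-1/3}\big(G^{\eps_n}(\mathbf 1,\mathbf n)-4n\big)$ converges to the GUE Tracy--Widom distribution.
\end{corollary}

\begin{remark}
We prove only the upper half of \eqref{pred}. We give no matching lower bound, and we do not remove the logarithmic factor or identify the constant $a$. We have not tried to optimize $C$.
\end{remark}

To our knowledge, the best previous upper bound is the superpolynomial one of \cite{SSZ}. The idea of bounding the effect of the reinforcement by induction on the scale comes from that paper. The comparison of passage time profiles with tilted Busemann functions goes back to \cite{CP,BBS}. Our exact inputs are Shen's independence argument \cite{Shen} and the theorem of Fan and Sepp\"al\"ainen \cite{FS} that the Busemann process on one edge has independent increments in the direction. For further results on the joint law of Busemann functions, see \cite{BEMSS,BS}.

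These inputs combine as follows. We reinforce the diagonal one site at a time, from the bottom up. A site matters only if the current geodesic passes through it. In that case the unperturbed Busemann profile with tilt $\theta\approx K^{-1/3}$ must peak at this site, up to an error equal to the gain at scale $K$. If that gain is $\alpha K^{1/3}$, each scale changes the probability of such a peak by a factor of only $1+O(\alpha)$. Each side of the site then contributes $n^{-1/3}e^{O(\alpha\log n)}$, and the two sides are independent. Summing over the $n$ sites, the induction closes as long as $\alpha\log n$ is small.

\subsection{Organization of the paper}

Section \ref{prelim} contains the persistence estimate for Busemann increments and the basic properties of the gain. Theorem \ref{finite} is proved in Section \ref{pf}, and Theorem \ref{main} and Corollary \ref{tw} in Section \ref{last}. Routine tail bounds are collected in the Appendix.

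\section{Preliminaries}\label{prelim}

\subsection{Queues and independence}

Let $A$ and $S$ be independent bi-infinite i.i.d.\ exponential sequences, where $A$ has the smaller rate. The sojourn times, departures and dual weights of the queue with arrivals $A$ and services $S$ are
\[
Q_k=\sup_{l\le k}\Big(\sum_{i=l}^kS_i-\sum_{i=l+1}^kA_i\Big),\qquad D_k=S_k+(A_k-Q_{k-1})^+,\qquad R_k=A_k\wedge Q_{k-1}.
\]
We denote these sequences by $Q(A,S)$, $D(A,S)$ and $R(A,S)$. Put $X^a_i=B^a((i-1,0),(i,0))$. We need four results of \cite{FS}.

\begin{itemize}
\item[(Q1)] The pair $(D(A,S),R(A,S))$ has the same law as $(A,S)$ \cite[Lemma B.2]{FS}.
\item[(Q2)] $D(D(A',A),S)=D(D(A',R(A,S)),D(A,S))$ whenever the queues are well defined. See \cite[Section 4]{FS} or \cite[Proposition 3.4]{Shen}.
\item[(Q3)] Let $a_1>\dots>a_m$, and let $A^j$ be independent i.i.d.\ $\Exp(a_j)$ sequences. Then $(X^{a_1},\dots,X^{a_m})$ has the law of $\big(A^1,D(A^2,A^1),D(D(A^3,A^2),A^1),\dots\big)$ \cite[Theorem 3.2]{FS}.
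\item[(Q4)] Let $1>r_1>\dots>r_m>0$ and $M_j=B^{1-r_j}((0,0),(0,1))$. Then $M_1\sim\Exp(r_1)$ and the differences $M_j-M_{j-1}$ are mutually independent. The $j$th difference is $0$ with probability $r_j/r_{j-1}$ and is otherwise $\Exp(r_j)$. This is \cite[Theorem 3.4]{FS}, reflected in the diagonal.
\end{itemize}

Theorem 2.1 of \cite{Shen} assigns one direction to each edge. We need many directions on each edge, and the row-swapping argument of \cite{Shen} extends to this case. Related swaps are used in \cite{BEMSS}.

\begin{proposition}\label{ind}
Let $a_1>\dots>a_m$ and $1\le l<m$. The collections $\{X^{a_j}_i: j\le l,\ i\ge1\}$ and $\{X^{a_j}_i: j>l,\ i\le0\}$ are independent.
\end{proposition}

\begin{proof}
By definition, $D_k$ and $R_k$ depend on the entries of $(A,S)$ with index at most $k$. Conversely, $A_k$ and $S_k$ are almost surely functions of the entries of $(D,R)$ with index at least $k$. Indeed, the recursion $Q_k=S_k+(Q_{k-1}-A_k)^+$ gives
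\[
S_k=D_k\wedge Q_k,\qquad A_k=R_k+(D_k-Q_k)^+,\qquad Q_{k-1}=R_k+(Q_k-D_k)^+ .
\]
We have $Q_k\le D_k$ exactly when $Q_{k-1}\le A_k$, and by ergodicity this happens for arbitrarily large $k$. Iterating the last identity therefore yields $Q_{k-1}=\sup_{h\ge k}\big(\sum_{i=k}^hR_i-\sum_{i=k}^{h-1}D_i\big)$, which proves the claim.

Realize the $X^{a_j}$ as in (Q3), and stack the sequences $A^j$ as rows with $A^1$ on top. Then $X^{a_j}$ is the \textit{output} of row $j$, obtained by feeding it through all the rows above it. A \textit{swap} takes a row $A$ directly below a row $S$ of larger rate, and replaces them by $R(A,S)$ below $D(A,S)$. By (Q1), it exchanges the two rates and keeps all entries of the stack independent. By (Q2), it does not change the output of any row further down.

For $j=2,\dots,l$ in turn, bring row $j$ to the top by $j-1$ swaps. After step $j$ the top row is $X^{a_j}$. Consider the final stack, whose entries are independent. Undoing the swaps shows that the first collection is a function of its entries with index at least $1$. For $j>l$, the sequence $X^{a_j}$ is still the output of row $j$. Hence the second collection is a function of the entries with index at most $0$.
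\end{proof}

\subsection{A persistence estimate in many directions}

\begin{proposition}\label{edge}
Let $a_1<\dots<a_m<a'<1$ and $r_j=a'-a_j$. Let $S$ be an i.i.d.\ $\Exp(a')$ sequence independent of $(X^{a_j})_j$. For all $x_1,\dots,x_m\ge0$,
\[
\P\big(Q_0(X^{a_j},S)\le x_j\text{ for all }j\big)\le r_m x_1\exp\Big(\sum_{j=2}^m r_{j-1}x_j\Big).
\]
\end{proposition}

\begin{proof}
By \eqref{rec}, $B^a((0,0),(0,1))=Q_0(X^a,\omega_{(\cdot,1)})$, and the weights on row $1$ are independent of all the $X^a$. The queueing maps are homogeneous, so (Q3) shows that $(a'X^{a_j})_j$ has the law of $(X^{a_j/a'})_j$. After rescaling, the variables $M_j=Q_0(X^{a_j},S)$ therefore have the law described in (Q4). The event in question forces $M_1\le x_1$ and $M_j-M_{j-1}\le x_j$. Its probability is at most
\[
r_1x_1\prod_{j=2}^m\Big(\frac{r_j}{r_{j-1}}+r_jx_j\Big)=r_mx_1\prod_{j=2}^m(1+r_{j-1}x_j).\qedhere
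\]
\end{proof}

Fix two rows $y^-<y^+$ and two tilts $\theta,\delta>0$. Define a two-sided walk by
\begin{equation}\label{walk}
Z^{\theta,\delta}(s)=B^{\frac12\pm\theta}(\by^-,\by^-+s\mathbf e_1)+\wt B^{\frac12\mp\delta}(\by^++s\mathbf e_1,\by^+),
\end{equation}
with the upper signs for $s\ge0$ and the lower signs for $s\le0$. It has negative drift on both sides. It does not depend on the weights strictly between the two rows.

\begin{proposition}\label{pers}
Let $\theta_1\le1/40$, $0<\theta_{j+1}\le\theta_j/2$, $\delta=\theta_m$ and $x_j\ge1$. With an absolute constant $C$,
\[
\P\big(Z^{\theta_j,\delta}(s)\le x_j\text{ for all }s\in\Z\text{ and }j\le m\big)\le C\delta^2x_1^2\exp\Big(4\sum_{j=2}^m\theta_{j-1}x_j\Big).
\]
\end{proposition}

\begin{proof}
The two terms in \eqref{walk} depend on disjoint half-planes. So we may replace the base points $\by^-$ and $\by^+$ by $(0,0)$ and $(0,1)$ without changing the law. Apply Proposition \ref{ind} to $B$, and after rotation to $\wt B$. It shows that the right halves of the $m$ walks are jointly independent of the left halves. Put $r_j=\theta_j+\delta\le2\theta_j$, so that $\sum_jr_j\le1/10$. It suffices to bound the probability for each side by $Cr_mx_1\exp(\sum_{j\ge2}r_{j-1}x_j)$.

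For the left side, let $Y\sim\Exp(\frac12+\delta)$ be an additional independent variable. The variables $Y+\sup_{s\le0}Z^{\theta_j,\delta}(s)$ have the joint law of $Q_0(X^{1/2-\theta_j},S)$, where $S$ has rate $\frac12+\delta$. Intersect our event with $\{Y\le1\}$ and apply Proposition \ref{edge} with the thresholds $x_j+1$.

For the right side, we move the maximum to a vertical line. Write $B=B^{1/2+\theta_j}$ and $\wt B=\wt B^{1/2-\delta}$, and maximize
\[
B((0,0),(0,-l))+G((1,-l),(s,0))+\wt B((s,1),(1,1))
\]
over $l\ge0$ and $s\ge1$. By \eqref{rec} and its cases of equality, the two orders of maximization give
\[
Y'+\sup_{s\ge1}Z^{\theta_j,\delta}(s)=\sup_{l\ge0}\big[\wt B((1,-l),(1,1))-B((0,-l),(0,0))\big],
\]
where $Y'=\wt B((0,1),(1,1))\sim\Exp(\frac12-\delta)$.

The right-hand side is a sojourn time. Its services are the vertical increments of $\wt B$ below $(1,1)$. These are i.i.d.\ $\Exp(\frac12+\delta)$ and independent of $Y'$, since all these edges lie on one down-right path. Its arrivals are the vertical increments of $B$ below $(0,0)$. They depend only on the weights in $\Z_{\le0}^2$, so they are independent of the services and of $Y'$. By reflection, their joint law over $j$ is that of $(X^{1/2-\theta_j}_i)_{i\le0}$. Now condition on $Y'$ and apply Proposition \ref{edge} with the thresholds $x_j+Y'$. This gives the required bound, because $\E[(1+Y')e^{Y'/10}]\le C$.
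\end{proof}

\subsection{The gain}

\begin{proposition}\label{gain}
If the interval $I$ is disjoint from $T$, then $G^{T\cup I}(p,q)\le G^T(p,q)+\Delta(I)$ for all $p\le q$. The gain is increasing in $I$, subadditive over adjacent intervals, and satisfies $\Delta(I)\le2\eps\sum_{t\in I}\omega_{\bt}$.
\end{proposition}

\begin{proof}
Take a geodesic for $G^{T\cup I}(p,q)$. If it visits a diagonal point indexed by $I$, let $\mathbf i$ and $\mathbf j$ be the first and last such points. Replace the segment between them by a geodesic for $G(\mathbf i,\mathbf j)$. The old segment has reinforced weight at most $G^\eps(\mathbf i,\mathbf j)$, and the new one has weight at least $G(\mathbf i,\mathbf j)$. This proves the first claim, which implies subadditivity. The other claims follow from the definition.
\end{proof}

Subadditivity turns a bound on the mean into a bound on all moments.

\begin{proposition}\label{mom}
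Let $\alpha\ge\eps$, and suppose that $\E\Delta_k\le\alpha k^{1/3}$ for all $k<n$. Then $\|\Delta_k\|_p\le Cp^5\alpha k^{1/3}$ for all $k\le n$ and $p\ge6$. Consequently $\P(\Delta_k>x\alpha k^{1/3})\le Ce^{-cx^{1/5}}$. The constants are absolute.
\end{proposition}

\begin{proof}
Rosenthal's inequality \cite{JSZ} states that for independent $V_i\ge0$,
\[
\Big\|\sum V_i\Big\|_p\le C_0\,p\max\Big\{\sum\E V_i,\ \Big(\sum\E V_i^p\Big)^{1/p}\Big\}
\]
with an absolute constant $C_0\ge1$. Let $m=\lceil(4C_0p)^6\rceil$ and $U=\max_{k\le n}k^{-1/3}\|\Delta_k\|_p<\infty$. For $k<m$ we have $\|\Delta_k\|_p\le2\eps pk\le2pm^{2/3}\alpha k^{1/3}$.

Now let $k\ge m$. Since $\Delta(I)$ depends only on the weights in $I\times I$, the variable $\Delta_k$ is at most a sum of $m$ independent copies of $\Delta_{\lceil k/m\rceil}$. Hence
\[
k^{-1/3}\|\Delta_k\|_p\le C_0p\,(2/m)^{1/3}\max\{m\alpha,m^{1/6}U\}\le\max\{2C_0pm^{2/3}\alpha,\ U/2\}.
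\]
It follows that $U\le Cp^5\alpha$. The tail bound is Markov's inequality with $p$ a small multiple of $x^{1/5}$.
\end{proof}

\section{Proof of Theorem \ref{finite}}\label{pf}

Let $b$ be a large absolute integer. The conditions on it appear in Sections \ref{reg} and \ref{close}. Constants $C,c$ may depend on $b$ unless they are called absolute, and $\eps$ is small depending on $b$. Set
\[
\lambda=|\log\eps|^6,\qquad \alpha=\eps\lambda^{55}.
\]
We prove by induction on $n$ that
\begin{equation}\label{goal}
\E\Delta_n\le\alpha n^{1/3}\qquad\text{whenever}\quad \lambda^4\alpha\log n\le1 .
\end{equation}
This is Theorem \ref{finite} with $C=354$. For $n\le\lambda^{70}$ it follows from $\E\Delta_n\le2\eps n$. From now on, fix $n>\lambda^{70}$ with $\lambda^4\alpha\log n\le1$, and assume \eqref{goal} for all smaller sizes. In particular, Proposition \ref{mom} applies.

\subsection{Scales and good cells}

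Let $N$ be the smallest power of $b$ with $N\ge n$. A \textit{scale} is a power of $b$ between $\lambda^{12}$ and $N$. There are at most $\log n\le1/\eps$ scales, and $k_0$ denotes the smallest. To each scale we attach a tilt, and put
\[
\theta_K=\lambda^3K^{-1/3}\le\lambda^{-1},\qquad \delta=\theta_N,\qquad \Theta=\{\pm\theta_K: K\text{ a scale}\}.
\]
A \textit{cell} of scale $K$ is an interval $I=(mK,(m+1)K]\subset(0,N]$ with $m\in\Z$. Its \textit{strip} consists of the rows from $y^-(I)=(m-2)K$ to $y^+(I)=(m+3)K+1$. Each $t\in I$ is at distance between $2K$ and $3K$ from both of these rows. Define
\[
\err_K(p,q)=\lambda^{1/2}K^{1/3}\Big[1+\Big(\frac{|o(p)|+|o(q)|}{K^{2/3}}\Big)^{1/4}+\frac{|o(q)-o(p)|}{K^{2/3}}\Big].
\]
The cell $I$ is \textit{good} if the following two conditions hold, and \textit{bad} otherwise.
\begin{itemize}
\item[(G1)] Let $p\le q$ lie in the strip, with rows at distance $h\ge K/b^2$. Then $G(p,q)\le g(q-p)+\err_K(p,q)$. If moreover $|o(q)-o(p)|\le h/2$, then $G(p,q)-\omega_p-\omega_q\ge g(q-p)-\err_K(p,q)$.
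\item[(G2)] $\Delta\big([1,n]\cap(y^-(I),y^+(I))\big)\le\lambda\alpha K^{1/3}$.
\end{itemize}
Whether a cell is good depends only on the weights in its strip.

Next fix $t\in(0,N]$ and $\theta\in\Theta$. Let $a=\frac12+\theta$ and $\ell_a(x,y)=x/a+y/(1-a)$. The centered Busemann functions are
\[
H^\theta(p)=B^a(\bt,p)-\ell_a(p-\bt),\qquad \wt H^\theta(p)=\wt B^a(p,\bt)-\ell_a(\bt-p).
\]
The rotation $v\mapsto(N+1,N+1)-v$ exchanges $H$ and $\wt H$. It maps cells to cells and preserves (G1).

Let $\kappa=a^2/(1-a)^2$. Then $\kappa-1$ has the sign of $\theta$ and is comparable to it. For $v=(x,y)\ge0$ with $y>0$, and $d=x-\kappa y$, direct calculation gives
\begin{equation}\label{loss}
\phi(v):=\ell_a(v)-g(v)=\frac{1-a}a\big(\sqrt x-\sqrt{\kappa y}\big)^2\asymp\frac{d^2}{y+|d|},
\end{equation}
with absolute constants. For $p=(x,y)$, let $o_\theta(p)=(x-t)-\kappa(y-t)$ be its offset from the characteristic line through $\bt$. Set
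\[
\sigma_K=\lambda K^{-1/3}(1+|\theta|K^{1/3})^{1/2},\qquad m_K(p)=\sigma_K|o_\theta(p)|+\sigma_K^2K .
\]
Note that $\sigma_K\le\lambda^{-1}$, $\sigma_KK\ge\lambda$ and $\sigma_{K/b}\ge b^{1/6}\sigma_K$. Let $I_K$ be the cell of scale $K$ containing $t$, and consider the following property.
\begin{itemize}
\item[(H$_K$)] There is a number $h_K$ such that $|H^\theta(u)-h_K|\le m_K(u)$ for all $u$ on row $y^-(I_K)$.
\end{itemize}
Let $\mathcal T$ be the event that (H$_N$) holds for all $t\in(0,N]$ and $\theta\in\Theta$, both for the original and for the rotated weights. The next proposition is proved in the Appendix.

\begin{proposition}\label{rare}
Each cell is bad with probability at most $\eps^4$, and $\P(\mathcal T^c)\le\eps^4$.
\end{proposition}

\subsection{Regularity of the Busemann functions}\label{reg}

Busemann functions depend on infinitely many rows. The next proposition controls them using only $\mathcal T$ and the goodness of cells.

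\begin{proposition}\label{regular}
Assume $\mathcal T$. Let $t\in(0,N]$, and let $K$ be a scale such that $I_{K'}$ is good for every scale $K'\ge K$. Let $\theta\in\Theta$ and $\vartheta=|\theta|\vee\theta_K$. If the row of $p$ lies in $[t-K,t]$ or equals $y^-(I_K)$, then
\begin{equation}\label{Hbd}
|H^\theta(p)|\le C\lambda^{-1/2}\vartheta\,\big(|o(p)|+\vartheta K\big).
\end{equation}
The same bound holds for $\wt H^\theta(p)$ if the row of $p$ lies in $[t,t+K]$ or equals $y^+(I_K)$.
\end{proposition}

\begin{proof}
All constants in this proof are absolute. Suppose that $I_K$ is good and (H$_K$) holds. We show that \eqref{Hbd} holds, and that (H$_{K/b}$) holds if $K>k_0$. The proposition then follows by downward induction from $N$ and by rotation.

Write $H=H^\theta$, $\sigma=\sigma_K$ and $m=m_K$. In the strip of $I_K$ we have $|o-o_\theta|\le C|\theta|K$. Therefore
\begin{equation}\label{Em}
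\err_K(u,p)\le C\lambda^{1/2}\big(K^{1/3}+K^{-1/3}(|o(u)|+|o(p)|)\big)\le C\lambda^{-1/2}\big(m(u)+m(p)\big).
\end{equation}

Let the row of $p$ lie in $[t-K,t]$. It is between $K$ and $3K$ rows above $y^-(I_K)$. For $u\le p$ on row $y^-(I_K)$, \eqref{rec} gives
\begin{equation}\label{HL}
H(p)-H(u)\ge G(u,p)-\omega_u-\ell_a(p-u),
\end{equation}
with equality if $u$ is on the backward $a$-geodesic from $p$. First take $u$ with $|o_\theta(u)-o_\theta(p)|\le1$. Then (G1) and (H$_K$) give $H(p)-h_K\ge-Cm(p)$. Next take $u$ on the geodesic, and let $d=o_\theta(p)-o_\theta(u)$. By (G1), \eqref{loss} and \eqref{Em},
\[
H(p)-h_K\le3m(p)+2\sigma|d|-\frac{cd^2}{K+|d|}\le Cm(p)-\frac{cd^2}{2(K+|d|)} .
\]
The last step uses that $\sigma$ is small. Together, the two bounds give
\begin{equation}\label{stepA}
|H(p)-h_K|\le Cm(p)\qquad\text{and}\qquad\frac{d^2}{K+|d|}\le Cm(p).
\end{equation}
Since $H(\bt)=0$, we have $|h_K|\le C\sigma^2K$. Thus $|H(p)|\le Cm(p)$ on all the rows in the statement. This implies \eqref{Hbd}, because $\sigma\le2\lambda^{-1/2}\vartheta$.

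We turn to (H$_{K/b}$). The row $y^-(I_{K/b})$ lies in $[t-K,t]$. Pick $p_0$ on it with $|o_\theta(p_0)|\le1$, and put $h_{K/b}=H(p_0)$. Let $p$ be on the same row. If $|o_\theta(p)|\ge\sigma K$, then \eqref{stepA} gives $|H(p)-H(p_0)|\le C\sigma|o_\theta(p)|$.

If $|o_\theta(p)|<\sigma K$, then \eqref{stepA} shows that the point $u$ on the geodesic from $p$ has $|o_\theta(u)|\le C\sigma K$. Apply \eqref{HL} with this $u$ to both $p$ and $p_0$. Between $p-u$ and $p_0-u$ we have $|\partial_x\phi|\le C\sigma$. Hence
\begin{align*}
H(p)-H(p_0)&\le\phi(p_0-u)-\phi(p-u)+\err_K(u,p)+\err_K(u,p_0)\\
&\le C\sigma|o_\theta(p)|+C\lambda^{-1/2}\sigma^2K .
\end{align*}
Exchanging the roles of $p$ and $p_0$ gives the same bound for $H(p_0)-H(p)$. Choose $b$ so that $b^{1/6}\ge C$. Then for large $\lambda$ both cases give $|H(p)-H(p_0)|\le m_{K/b}(p)$.
\end{proof}

For later use, the first inequality in \eqref{Em} also shows that for any $\vartheta\ge\theta_K$,
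\begin{equation}\label{Ebd}
\err_K(p,q)\le C\lambda^{-1/2}\vartheta\,\big(|o(p)|+|o(q)|+\vartheta K\big).
\end{equation}

\subsection{Sites visited by a reinforced geodesic}

Call $t\in[1,n]$ \textit{active} if a geodesic for $G^T(\mathbf i,\mathbf j)$ passes through $\bt$, for some
\[
1\le i\le t-n/b,\qquad t+n/b\le j\le n,\qquad T\subset[i,t].
\]
Note that no site above $\bt$ is reinforced.

Let $I$ be a cell of scale $k<N$, and let $I'$ be the cell of scale $bk$ containing it. Form the walks \eqref{walk} on the rows $y^\pm=y^\pm(I')$. Put $x_K=\lambda\alpha K^{1/3}+\lambda^7(kK)^{1/6}$, and define
\[
\mathcal P_I=\big\{Z^{\theta_K,\delta}(s)\le x_K\text{ for all }s\in\Z\text{ and all scales }K>k\big\}.
\]
The strip of $I$ lies strictly between $y^-$ and $y^+$. Hence $\mathcal P_I$ is independent of the weights in that strip.

\begin{proposition}\label{PI}
$\P(\mathcal P_I)\le C\lambda^{46}(k/N)^{2/3}$.
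\end{proposition}

\begin{proof}
We may assume $N\ge\lambda^{60}k$, since otherwise the bound exceeds $1$. Apply Proposition \ref{pers} to the scales $K\ge\lambda^{60}k$. At the smallest of them, $x_K\le C\lambda^{20}k^{1/3}$. The sum in the exponent is at most
\[
C\sum_{K\ge\lambda^{60}k}\big(\lambda^4\alpha+\lambda^{10}(k/K)^{1/6}\big)\le C(\lambda^4\alpha\log n+1)\le C .
\]
Since $\delta=\lambda^3N^{-1/3}$, the claim follows.
\end{proof}

\begin{proposition}\label{active}
Assume $\mathcal T$. If $I$ contains an active site and all larger cells containing $I$ are good, then $\mathcal P_I$ occurs.
\end{proposition}

\begin{proof}
Let $t\in I$ be active, with data $i,j,T$ and geodesic $\gamma$. Proposition \ref{regular} applies to $t$ at every scale above $k$. Fix a scale $K>k$ and an integer $s\ne0$, and let $\pm$ be the sign of $s$. Write
\[
\theta=\theta_K,\qquad B=B^{\frac12\pm\theta},\qquad H=H^{\pm\theta},\qquad \wt B=\wt B^{\frac12\mp\delta},\qquad \wt H=\wt H^{\mp\delta}.
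\]
Also let $r=\bt+s\mathbf e_1$, $r^-=\by^-+s\mathbf e_1$ and $r^+=\by^++s\mathbf e_1$. We must show that $Z:=Z^{\theta,\delta}(s)\le x_K$.

\medskip\noindent\textit{Step 1: large $|s|$.} The drift of the walk is at most $-\theta$. So \eqref{Hbd} at scale $K$ gives
\[
Z\le H(r^-)-H(\by^-)+\wt H(r^+)-\wt H(\by^+)-\theta|s|\le C\lambda^{-1/2}\theta(|s|+\theta K)-\theta|s| .
\]
This is negative if $|s|\ge\lambda^{-1/4}\theta K$. We may therefore assume that
\begin{equation}\label{smalls}
|s|\le\lambda^{-1/4}\theta K\le\lambda^{-1/4}\delta N .
\end{equation}

\medskip\noindent\textit{Step 2: the Busemann geodesics from $r$ meet $\gamma$.} Let $q$ be a point of row $i$ on the backward geodesic of $B$ from $r$. We claim that $o(q)$ and $s$ have strictly opposite signs. Suppose not. For the vector $r-q$, the quantity $d$ in \eqref{loss} is $s-o(q)-(\kappa-1)(t-i)$. Since $t-i\ge N/b^2$, \eqref{smalls} gives $|d|\ge c(|o(q)|+\theta N)$. Thus
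\[
\phi(r-q)\ge c\,\theta\,(|o(q)|+\theta N).
\]
On the other hand, $G(q,r)\ge B(q,r)$. So (G1), \eqref{Hbd} and \eqref{Ebd} at scale $N$ give
\[
\phi(r-q)\le H(q)-H(r)+\err_N(q,r)\le C\lambda^{-1/2}\theta\,(|o(q)|+\theta N).
\]
This is a contradiction for large $\lambda$.

By planarity, the backward geodesic from $r$ meets $\gamma$ at a point $p$ between $\mathbf i$ and $\bt$. The rotated argument, with $\delta$ in place of $\theta$, shows that the forward geodesic of $\wt B$ from $r$ meets $\gamma$ at a point $p'$ between $\bt$ and $\mathbf j$.

\medskip\noindent\textit{Step 3: only the gain at scale $K$ matters.} We claim that
\begin{equation}\label{psi}
G^\eps(\bd,\bt)-\omega_{\bd}-B(\bd,\bt)\le\lambda\alpha K^{1/3}\qquad\text{for all }1\le d\le t .
\end{equation}
If $t-d\le K$, this follows from \eqref{rec} and (G2). Otherwise $L/b<t-d\le L$ for some scale $L>K$. We use (G1), (G2), \eqref{Hbd} and \eqref{Ebd} at scale $L$. The left side of \eqref{psi} is at most
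\[
\Delta([d,t])-\phi(\bt-\bd)+H(\bd)+\err_L(\bd,\bt)\le\lambda\alpha L^{1/3}-(c-C\lambda^{-1/2})\theta^2L .
\]
This is negative, because $\theta^2L\ge\lambda^6L^{1/3}$.

\medskip\noindent\textit{Step 4: optimality of $\gamma$.} Consider the path from $p$ through $r$ to $p'$ along the two Busemann geodesics. Its weight without reinforcement is
\[
\omega_p+B(p,r)+\wt B(r,p')+\omega_{p'}-\omega_r .
\]
Let $\bd$ be the first diagonal point on the part of $\gamma$ from $p$ to $\bt$. Cut $\gamma$ at $\bd$ and $\bt$. Apply \eqref{psi} to the middle piece, and \eqref{rec} to the other two, which carry no reinforcement. The reinforced weight of $\gamma$ from $p$ to $p'$ is then at most
\[
\omega_p+B(p,\bt)+\lambda\alpha K^{1/3}+\wt B(\bt,p')+\omega_{p'} .
\]
Since $\gamma$ is optimal, the first of these two quantities does not exceed the second. That is,
\begin{equation}\label{rowt}
B(\bt,r)+\wt B(r,\bt)-\omega_r\le\lambda\alpha K^{1/3}.
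\end{equation}

\medskip\noindent\textit{Step 5: moving to the rows $y^\pm$.} By additivity,
\[
Z=\big[B(\bt,r)+\wt B(r,\bt)-\omega_r\big]+\big[B(\by^-,\bt)+\wt B(\bt,\by^+)\big]-\big[B(r^-,r)+\wt B(r,r^+)-\omega_r\big].
\]
The first bracket is bounded in \eqref{rowt}. For the second, use $\ell_a(1,1)=4+O((a-\frac12)^2)$ and \eqref{Hbd} at scale $bk$. It is at most $4(y^+-y^-)+C\lambda^6k^{1/3}$. For the third, use \eqref{rec} and the lower bound in (G1) for $I'$. The points $r^-,r,r^+$ all have offset $s$, and $|s|\le\lambda^3K^{2/3}$. So the third bracket is at least $4(y^+-y^-)-C\lambda^2(kK)^{1/6}$. Altogether, $Z\le x_K$.
\end{proof}

\subsection{The induction step}\label{close}

Fix $i\le j$ in $[1,n]$. Let $n'=\lceil n/b\rceil$ and $T=[i+n',j-n']$, which may be empty. Cover $[1,n]$ by $b$ consecutive blocks of length $n'$, and let $\Delta^*$ be the largest of their gains. The set $[i,j]\setminus T$ splits into at most four intervals, each inside one block. Proposition \ref{gain} therefore gives
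\[
G^\eps(\mathbf i,\mathbf j)-G^T(\mathbf i,\mathbf j)\le4\Delta^* .
\]
Now reinforce the sites of $T$ in increasing order, and let $\eta_t\ge0$ be the increase in the passage time from $\mathbf i$ to $\mathbf j$ caused by site $t$. If $\eta_t>0$, then $t$ is active. Moreover, Proposition \ref{gain} gives $\sum_{t\in I\cap T}\eta_t\le\Delta(I\cap[1,n])$ for every cell $I$.

Let $\mathcal G$ be the event that $\mathcal T$ occurs and the cell $(0,N]$ is good. On $\mathcal G$, assign to each active $t$ the largest bad cell containing it, or its cell of scale $k_0$ if there is no bad one. By Proposition \ref{active}, the event $\mathcal P_I$ occurs for the assigned cell $I$. Grouping the $\eta_t$ by cell gives a bound that does not involve $i$ or $j$. Hence
\begin{equation}\label{dec}
\Delta_n\le4\Delta^*+\Delta_n1_{\mathcal G^c}+\sum_{|I|=k_0}\Delta(I)1_{\mathcal P_I}+\sum_{k_0<|I|<N}\Delta(I\cap[1,n])\,1_{\{I\text{ bad}\}}1_{\mathcal P_I},
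\end{equation}
where the sums run over cells. We show that each of the four terms has mean at most $\frac14\alpha n^{1/3}$.

By Proposition \ref{mom}, $\E\Delta^*\le b^{1/6}\|\Delta_{n'}\|_6\le Cb^{-1/6}\alpha n^{1/3}$ with an absolute constant $C$. This handles the first term when $b$ is large. By the Cauchy--Schwarz inequality and Propositions \ref{mom} and \ref{rare}, the second term has mean at most $C\eps^2\alpha n^{1/3}$.

In the two sums, $1_{\mathcal P_I}$ is independent of the other factors. By Proposition \ref{PI}, the third term has mean at most
\[
\frac N{k_0}\cdot2\eps k_0\cdot C\lambda^{46}(k_0/N)^{2/3}\le C\eps\lambda^{54}n^{1/3}=C\lambda^{-1}\alpha n^{1/3}.
\]
In the fourth term we use the Cauchy--Schwarz inequality again. The cells of scale $k$ contribute at most
\[
\frac Nk\cdot C\eps^2\alpha k^{1/3}\cdot C\lambda^{46}(k/N)^{2/3}\le C\eps^2\lambda^{46}\alpha n^{1/3},
\]
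and there are at most $1/\eps$ scales. For small $\eps$, \eqref{dec} thus gives $\E\Delta_n\le\alpha n^{1/3}$. This completes the proof of \eqref{goal} and of Theorem \ref{finite}. \qed

\section{Proofs of Theorem \ref{main} and Corollary \ref{tw}}\label{last}

\begin{proof}[Proof of Theorem \ref{main}]
Split a long diagonal segment into blocks of length $n$. Proposition \ref{gain} gives $\mu(\eps)\le4+\E\Delta_n/n$ for every $n$. Take $n=\lfloor\exp(\eps^{-1}\lambda^{-59})\rfloor$, for which \eqref{goal} holds. For small $\eps$,
\[
\frac14-J(\eps)=\frac{\mu(\eps)-4}{4\mu(\eps)}\le\alpha n^{-2/3}\le\exp(-\eps^{-1}\lambda^{-60}).
\]
This is the theorem with $C=360$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{tw}]
Take $C=355$. For large $n$ we have $\eps_n|\log\eps_n|^{354}\le1/\log n$. Then \eqref{goal} applies and gives $\E\Delta_n\le n^{1/3}/\log n$. Since $0\le G^{\eps_n}(\mathbf 1,\mathbf n)-G(\mathbf 1,\mathbf n)\le\Delta_n$, the claim follows from the Tracy--Widom limit for $G(\mathbf 1,\mathbf n)$ \cite{Joh}.
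\end{proof}

\appendix
\section{Appendix: Tail estimates}

\subsection{Passage times}

We use the following consequence of \cite[Theorem 4.2(i),(ii)]{BGZ} and \cite[Theorem 2]{LR}. Take a parallelogram of length $r$ and width $O(r^{2/3})$, with antidiagonal short sides and with slope in a fixed compact subset of $(0,\infty)$. Let $U_1$ and $U_2$ be its first and last thirds. For large $r$ and all $x\ge0$,
\begin{equation}\label{par}
\P\Big(\max_{p\in U_1,\,q\in U_2}|G(p,q)-g(q-p)|\ge xr^{1/3}\Big)\le Ce^{-cx}.
\end{equation}

For arbitrary slopes we need only an upper tail. For $v=(v_1,v_2)\in\Z^2_{\ge0}\setminus\{0\}$,
\begin{equation}\label{one}
\P\big(G(0,v)\ge g(v)+x|v|_1^{1/2}\big)\le Ce^{-cx}.
\end{equation}
On the axes, this is a tail bound for a gamma variable. Off the axes, take $a=\sqrt{v_1}/(\sqrt{v_1}+\sqrt{v_2})$ in \eqref{rec}. Then $B^a(0,v)$ has mean $g(v)$. It is a sum of two gamma variables, each with shape at least $1$ and variance at most $2|v|_1$, and \eqref{one} follows.

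\subsection{Proof of Proposition \ref{rare}}

By Proposition \ref{mom}, (G2) fails with probability at most $Ce^{-c\lambda^{1/5}}$.

For (G1), a union bound shows that, outside an event of probability $Ce^{-c\lambda^{1/2}}$, we have $\omega_p+\omega_q\le\frac12\err_K(p,q)$ throughout the strip. Classify the pairs by $i=\lfloor o(p)/K^{2/3}\rfloor$ and $j=\lfloor o(q)/K^{2/3}\rfloor$, and put $w=1+|i-j|$. Then
\[
\err_K(p,q)\ge c\lambda^{1/2}K^{1/3}(|i|^{1/4}+w).
\]

First consider the pairs with $|o(q)-o(p)|\le h/2$. Divide the rows of the strip into ranges of length about $K/(b^3w)$, and group the pairs by the ranges of $p$ and $q$. For each $(i,j)$ there are at most $Cw^2$ groups. Each group fits in one parallelogram as in \eqref{par}, with $r$ comparable to $K$. So it violates one of the two inequalities with probability at most $C\exp(-c\lambda^{1/2}(|i|^{1/4}+w))$.

For the remaining pairs, $w\ge cK^{1/3}$ and $|q-p|_1\le CwK^{2/3}$. For each $(i,j)$ there are at most $CK^{10/3}\le Cw^{10}$ of them. By \eqref{one}, each violates the upper bound with probability at most
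\[
C\exp\big(-c\lambda^{1/2}(|i|^{1/4}+w)w^{-1/2}\big)\le C\exp\big(-c\lambda^{1/2}(|i|^{1/8}+w^{1/2})\big).
\]
Summing over $i$ and $j$ shows that (G1) fails with probability at most $Ce^{-c\lambda^{1/2}}$. Since $\lambda^{1/5}=|\log\eps|^{6/5}$, a cell is bad with probability at most $\eps^4$.

It remains to treat $\mathcal T$. Fix $\theta\in\Theta$ and write $\sigma=\sigma_N$. On row $-2N$, the increments of $H^\theta$ are i.i.d.\ centered exponential variables that do not depend on $t$. For a fixed point $z$ of this row, the maximal inequality for the exponential martingale gives
\[
\P\Big(|H^\theta(u)-H^\theta(z)|>\tfrac12\sigma|u-z|+\tfrac12\sigma^2N\text{ for some $u$ on the row}\Big)\le4e^{-c\sigma^3N}.
\]
As $t$ varies, the zero of $o_\theta$ on this row moves over a distance at most $C|\theta|N$. So there is a set of $C(1+|\theta|N^{1/3})$ points $z$ that contains, for each $t$, a point with $|o_\theta(z)|\le\sigma N$. Off the corresponding events, (H$_N$) holds for every $t$, with $h_N=H^\theta(z)$.

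Since $\sigma^3N=\lambda^3(1+|\theta|N^{1/3})^{3/2}$, the failure probability for one tilt is at most $Ce^{-c\lambda^3}$. There are at most $2/\eps$ tilts and two orientations. Hence $\P(\mathcal T^c)\le\eps^4$. \qed

\end{document}
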